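\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{setting}[thm]{Setting}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dR}{\mathrm{dR}}
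\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Ha}{\mathrm{Ha}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}

\title[$F$-purity along log canonical centers]{$F$-purity along log canonical centers and minimal compactifications of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, modulo all large primes, the Cartier operator on the direct image of a canonical sheaf has torsion-free cokernel. It follows that the non-$F$-pure locus of a log canonical variety is, modulo all large primes, a union of log canonical centers. We deduce that the minimal compactification of every Shimura variety is of dense $F$-pure type. For the Siegel modular variety of genus $g$, we show that $F$-purity holds exactly when $p\geq g$.
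\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A non-compact Shimura variety has two kinds of compactifications. The toroidal ones can be chosen smooth, and much is known about Frobenius structures on them. Their integral models are constructed in \cite{fc90} in the Siegel case and in \cite{mad19} for Hodge type. The prismatic realization is extended to them in \cite{ino25}, and the universal shtuka in \cite{mw26}. The minimal compactification is canonical but singular. In characteristic zero it is log canonical, by \cite[Proposition 3.4]{mum77} (see also \cite{ale96}). This paper studies how Frobenius acts on these singularities.

The expected counterpart of log canonicity in characteristic $p$ is $F$-purity, that is, the local splitting of $\cO\to F_*\cO$. A complex variety is of \emph{dense $F$-pure type} if a Zariski dense set of its reductions is $F$-pure. A normal $\bQ$-Gorenstein variety of dense $F$-pure type is log canonical \cite{hw02}, and the converse is a long-standing conjecture. For klt singularities it is a theorem of Hara \cite{har98} and Mehta--Srinivas \cite{ms97}. Fujino--Takagi \cite{ft13} prove it for isolated singularities whose associated Calabi--Yau variety has dimension at most two. In general it follows from the weak ordinarity conjecture of Musta\c{t}\u{a}--Srinivas (\cite{mus11}, \cite{tak13}; see also \cite{bst17}), which is open already for abelian varieties.

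Minimal compactifications lie outside the known cases. Their singularities are usually not isolated, and the toroidal boundary above them contains families of abelian varieties of arbitrarily large dimension. These families typically have non-ordinary members modulo every prime. Our first result proves the conjecture for all of them, including the exceptional types.

\begin{mainthm}[see Theorem \ref{shimura}]\label{main shimura}
Let $(G,X)$ be a Shimura datum with reflex field $E$, and let $K\subset G(\bA_f)$ be an open compact subgroup. The reduction of $\Sh_K^{\min}(G,X)$ at $v$ is $F$-pure for all but finitely many of the places $v$ of $E$ with $E_v=\bQ_p$. In particular, $\Sh_K^{\min}(G,X)$ is of dense $F$-pure type.
\end{mainthm}

The condition $E_v=\bQ_p$ is needed for Picard modular surfaces (Remark \ref{picard}). The finite exceptional set can contain primes of hyperspecial level. In the Siegel case we determine which ones.

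\begin{mainthm}[see Theorem \ref{siegel}]\label{main siegel}
Let $g\geq 2$, $N\geq 3$ and $p\nmid N$. The minimal compactification of $\cA_{g,N}\otimes\overline{\bF}_p$ is $F$-pure if and only if $p\geq g$. Its non-$F$-pure locus consists of the non-ordinary points of the boundary strata $\cA_{g-\rho,N}$ with $\rho\geq p$.
\end{mainthm}

Theorem \ref{main shimura} comes from a result on arbitrary log canonical pairs. It says that the behavior found in Theorem \ref{main siegel}, where $F$-purity fails along a proper subvariety of a stratum, occurs only at finitely many primes.

\begin{mainthm}[see Theorem \ref{lc thm}]\label{main lc}
Let $(X,\Delta)$ be a complex log canonical pair, with $r(K_X+\Delta)$ Cartier. In a general reduction to characteristic $p\equiv 1\pmod r$, the non-$F$-pure locus of $(X,\Delta)$ is a union of reductions of log canonical centers. Thus $F$-purity can be checked at the generic points of the minimal log canonical centers. If $\Delta=0$, no congruence condition is needed.
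\end{mainthm}

For example, the conjecture holds for every log canonical variety whose log canonical centers have codimension at most three (Corollary \ref{codim three}). Theorem \ref{main lc} rests in turn on the following analogue of Koll\'ar's torsion-freeness theorem.

\begin{mainthm}[see Theorem \ref{torsion free}]\label{main cartier}
Let $S\to T$ be a surjective projective morphism from a smooth complex variety to an affine variety. In a general reduction to characteristic $p$, the cokernel of the Cartier operator on $H^0(S,\omega_S)$ is a torsion-free $\cO(T)$-module.
\end{mainthm}

For a birational morphism this says that the Cartier operator is surjective, which goes back to \cite{har98} and \cite{ms97}. For fibers of positive dimension, surjectivity can fail at infinitely many primes, as it does for the product of $T$ with an elliptic curve.

We now outline the proof of Theorem \ref{main cartier}. The Cartier operator kills exact forms. Hence its image on $H^0(S,\omega_S)$ equals its image on the $\cD$-module that $H^0(S,\omega_S)$ generates inside the Gauss--Manin system $\cM$. By the theorem of Deligne--Illusie and the decomposition theorem, it is surjective on all of $\cM$. It remains to compare the images of the simple constituents of $\cM$. The theorem of the fixed part shows that the crystalline Frobenius normalizes the algebra of horizontal endomorphisms. So on each isotypic component it is the tensor product of a map of connections with a constant map. This forces the image of any submodule of $\cM$ to be a direct summand.

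\begin{rem}
The use of minimal strata of a dlt model follows \cite{ft13}. The restriction of a Frobenius splitting to a center is Schwede's $F$-adjunction \cite{sch09}, and its relation with Hasse invariants is studied in \cite{ds17}. The idea of controlling a Hasse invariant by differentiating along the Gauss--Manin connection goes back to Igusa and is developed in \cite{ogu01}.
\end{rem}

\begin{rem}
We do not prove the conjecture for all log canonical singularities. Theorem \ref{main lc} gives no information at a zero-dimensional center, such as the vertex of the cone over an abelian variety. Outside the Siegel case, we do not make the exceptional set in Theorem \ref{main shimura} explicit. The existence of the universal motive that motivates \cite{ino25} is not addressed here.
\end{rem}

\subsection*{Notation and conventions}\noindent

\begin{itemize}
\item Varieties are integral and quasi-projective. Shimura varieties are treated one geometric component at a time.
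\item The symbol $k$ denotes a perfect field of characteristic $p$, and $F$ is the absolute Frobenius. For an ideal $\fm$, the ideal generated by the $p$-th powers of its elements is $\fm^{[p]}$.
\item Finitely many objects of finite type over $\bC$ have a model over a finitely generated subring $A\subset\bC$. A subscript $A$ denotes the model, and a subscript $s$ its fiber at a closed point $s\in\Spec A$. In this context $k$ is the residue field of $s$.
\item A statement holds \emph{for general $s$} if, after enlarging $A$, it holds at all closed points. We take $A$ smooth over $\bZ$ and all enlargements flat. By Chevalley's theorem, a statement that is insensitive to finite extensions of $k$ then holds on a dense open subset of the original $\Spec A$.
\item We use freely that smoothness, normality, geometric integrality, dominance, and the formation of cohomology for projective morphisms pass to general $s$.
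\item We follow \cite{kol13} for pairs. A log canonical center is called an \emph{lc center}, and we count the ambient variety as one.
\end{itemize}

\section{Cartier operators and $F$-purity}

\subsection{Cartier operators}

Let $S$ be a smooth $k$-variety of dimension $n$. The Cartier operator $C\colon\omega_S\to\omega_S$ is additive and satisfies $C(f^p\alpha)=fC(\alpha)$. In \'etale coordinates $x_1,\dots,x_n$, and for $a\in\{0,\dots,p-1\}^n$, it sends $x^a\,dx$ to $dx$ if $a=(p-1,\dots,p-1)$ and to $0$ otherwise. It identifies $\omega_S/d\Omega_S^{n-1}$ with $\omega_S$. It extends to rational forms, commutes with separable extensions of the function field, preserves logarithmic forms, and commutes with residues. We set
\[
\kappa\colon H^n_{\dR}(S)\longrightarrow H^0(S,\omega_S/d\Omega_S^{n-1})\xrightarrow{\ C\ }H^0(S,\omega_S).
\]

\begin{thm}[Deligne--Illusie]\label{DI}
If $S$ lifts to $W_2(k)$ and $n<p$, then $\kappa$ is surjective.
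\end{thm}

\begin{proof}
By \cite[Corollaire 2.3]{di87}, $F_*\Omega_S^\bullet$ is the direct sum of its shifted cohomology sheaves. Properness is not required for this.
\end{proof}

Let $g\colon S\to U$ be smooth and projective of relative dimension $m$, with $U$ smooth and affine. Put $H=H^m_{\dR}(S/U)$ and $\lambda=H^0(S,\omega_{S/U})$. The relative Cartier isomorphism gives an $\cO(U)$-linear map
\[
c\colon H\longrightarrow H^0(S,\omega_{S/U}/d\Omega^{m-1}_{S/U})\cong F^*\lambda .
\]
For $\alpha\in\omega_U$, the wedge product with $\alpha$ defines a map $H\to H^n_{\dR}(S)$.

\begin{lem}\label{relative cartier}
The following statements hold.
\begin{enumerate}
\item The map $c$ is horizontal for the Gauss--Manin connection on $H$ and the canonical connection on $F^*\lambda$.
\item If $c(x)=\sum_j a_j\otimes\theta_j$, then $\kappa(\alpha\wedge x)=\sum_j C(a_j\alpha)\wedge\theta_j$.
\item Suppose that the Hodge spectral sequence of the generic fiber degenerates. At the generic point of $U$, the kernel of $c$ is the orthogonal complement, for Poincar\'e duality, of the image of the Frobenius map $F^*H\to H$.
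\end{enumerate}
\end{lem}

\begin{proof}
Choose coordinates $t$ on $U$ and relative coordinates $y_1,\dots,y_m$ locally on $S$. The inverse Cartier isomorphism sends $a\otimes f\,dy$ to the class of $af^p(y_1\cdots y_m)^{p-1}dy$. The derivations $\partial/\partial t_i$ act on this expression through $a$ alone, which gives (1). The coordinate formula for $C$ gives (2).

For (3), we work on the generic fiber. The conjugate spectral sequence, with terms $H^a(\cH^b)$, degenerates by a dimension count. So $c$ is onto, and $\Ker c$ is the step $a\geq 1$ of the conjugate filtration. The image of Frobenius is the step $a=m$, namely $F^*H^m(\cO)$. The product of these two steps lies in the step $a\geq m+1$ of $H^{2m}_{\dR}$, which is zero. By Serre duality they have complementary dimensions.
\end{proof}

\begin{dfn}\label{hasse}
Suppose that $\lambda$ is free with basis $\theta$ and commutes with base change. The \emph{Hasse invariant} is the function $h$ with $c(\theta)=h\otimes\theta$.
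\end{dfn}

By duality, $h$ describes Frobenius on $H^m(S,\cO_S)$. For an abelian scheme it is the determinant of the Hasse--Witt matrix, so it is invertible exactly on the ordinary locus. Lemma \ref{relative cartier} (2) gives
\begin{equation}\label{hasse formula}
C(\alpha\wedge\theta)=C(h\alpha)\wedge\theta .
\end{equation}

\subsection{$F$-pure pairs}

\begin{construction}\label{phi}
Let $X=\Spec R$ be a normal $k$-variety, $\Delta$ an effective $\bQ$-divisor, and $r$ a divisor of $p-1$. Suppose that $r(K_X+\Delta)$ is Cartier and generated by a rational $r$-canonical form $\eta$. Choose a nonzero rational top form $\eta_0$, write $\eta=u\eta_0^{\otimes r}$, and put
\[
\varphi(f)\coloneqq C\bigl(fu^{(1-p)/r}\eta_0\bigr)/\eta_0\qquad(f\in k(X)).
\]
This is independent of $\eta_0$, and $\varphi(a^pf)=a\varphi(f)$. Where $\eta_0$ generates $\omega_X$, the divisor of $u^{(1-p)/r}$ is $(p-1)\Delta$. Hence $\varphi(R)\subset R$ by normality, and $\varphi(R)$ is an ideal.
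\end{construction}

The pair $(X,\Delta)$ is \emph{$F$-pure} at $x$ if $\varphi(R)\not\subset\fm_x$. This is sharp $F$-purity in the sense of \cite{sch09}. It is an open condition, and it implies that $\cO_{X,x}\to F_*\cO_{X,x}$ splits. For $\Delta=0$ the converse holds, because $\varphi$ then generates $\mathrm{Hom}_R(F_*R,R)$.

\begin{lem}\label{adjunction}
Let $Y\to X$ be birational and let $S\subset Y$ be a subvariety of codimension $e$. Suppose that, at the generic point of $S$, the variety $Y$ has coordinates $y_1,\dots,y_n$ with $S=\{y_1=\dots=y_e=0\}$, and that $\eta=u\eta_0^{\otimes r}$ for a unit $u$ and $\eta_0=dy/(y_1\cdots y_e)$. Let $\eta_S=u|_S^{1/r}\Res_S\eta_0$, a top form of the field $k(S)(u|_S^{1/r})$. Then
\[
C(f|_S\,\eta_S)=\varphi(f)|_S\,\eta_S\qquad(f\in R).
\]
In particular, if $W$ is the closure of the image of $S$, then $\varphi$ induces a map $\varphi_W$ on $\cO(W)$. The pair is $F$-pure at $x\in W$ if and only if $\varphi_W(\cO(W))\not\subset\fm_x$.
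\end{lem}

\begin{proof}
Take residues in the definition of $\varphi$, and use $u^{1/r}=u^{(1-p)/r}(u^{1/r})^p$.
\end{proof}

\begin{lem}\label{trace}
Let $L'/L$ be a finite separable extension of fields of characteristic $p$. Let $\varphi\colon L'\to L'$ be additive, with $\varphi(a^pf)=a\varphi(f)$ and $\varphi(L)\subset L$. Then $\varphi$ commutes with $\Tr_{L'/L}$, and $\varphi=0$ if and only if $\varphi|_L=0$.
\end{lem}

\begin{proof}
The elements $ab^p$ with $a\in L$ and $b\in L'$ generate $L'$ additively. We have $\varphi(ab^p)=\varphi(a)b$ and $\Tr(ab^p)=a\Tr(b)^p$.
\end{proof}

\section{Cartier operators on direct images}

This section proves the following theorem.

\begin{thm}\label{torsion free}
Let $S\to T$ be a surjective projective morphism from a smooth complex variety to an affine variety. For general $s$, the $\cO(T_s)$-module
\[
H^0(S_s,\omega_{S_s})\big/C\bigl(H^0(S_s,\omega_{S_s})\bigr)
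\]
is torsion-free.
\end{thm}

Choose a finite surjection $T\to P=\bA^w$. A module over the domain $\cO(T_s)$ is torsion-free if it is so over $\cO(P_s)$. We may therefore replace $T$ by $P$.

\begin{setting}
We use the following notation:
\begin{itemize}
\item $g\colon S\to P$ is projective and surjective, $n=\dim S$ and $m=n-w$,
\item $t_1,\dots,t_w$ are the coordinates on $P$, and $\cO=\bC[t_1,\dots,t_w]$,
\item $\cD=\bigoplus_I\cO\,\partial^I$ is the Weyl algebra, with model $\cD_A=\bigoplus_I A[t]\,\partial^I$,
\item $\Omega=H^0(S,\omega_S)$, so that $\Omega_s=H^0(S_s,\omega_{S_s})$ for general $s$,
\item $U\subset P$ is a dense principal open subset over which $g$ is smooth,
\item $H=H^m_{\dR}(S_U/U)$ and $\lambda=H^0(S_U,\omega_{S_U/U})$.
\end{itemize}
\end{setting}

The $\cO_s$-module $\Omega_s$ is torsion-free. We will show that $C(\Omega_s)$ is a direct summand of it.

\subsection{The Gauss--Manin system}

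Fix a finite affine cover of $S$. Let $K$ be the total \v{C}ech complex of
\[
\Omega_S^{n+\bullet}\otimes_{\cO}\cD,\qquad
d(\alpha\otimes Q)=d\alpha\otimes Q+\sum_j dt_j\wedge\alpha\otimes\partial_jQ .
\]
This complex of right $\cD$-modules represents the direct image $g_+\omega_S$. The same formula defines $K_A$. The complex $K_A\otimes_{\cD_A}\cO_A$ computes $H^{n+\bullet}_{\dR}(S_A/A)$.

We use the decomposition theorem in the following form. The direct image of the canonical module of a smooth variety under a projective morphism is a direct sum of shifts of simple holonomic modules. This is \cite[Th\'eor\`eme 6.2.5]{bbd82}, combined with the Riemann--Hilbert correspondence \cite[Chapter 7]{htt08}.

Put $\cM=H^0(K)$, $\cM_A=H^0(K_A)$ and $\cM_s=\cM_A\otimes_Ak$. There is a map $\Omega\to\cM$ given by $\alpha\mapsto\alpha\otimes1$. Over $U$, the inclusion of $\omega_U\otimes\Omega^{m+\bullet}_{S/U}$ is a quasi-isomorphism, by exactness of the Koszul complex. This gives the usual identification $\cM|_U=\omega_U\otimes H$, which is also valid over $A$. We write $\kappa$ also for the composite
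\[
\cM_s\longrightarrow H^n_{\dR}(S_s)\longrightarrow\Omega_s .
\]
Its composite with $\Omega_s\to\cM_s$ is $C$. For $x\in\cM_s$ and $f\in\cO_s$ we have
\begin{equation}\label{kappa rules}
\kappa(xf^p)=f\kappa(x),\qquad \kappa(x\partial_j)=0 .
\end{equation}

\begin{prop}\label{surjective}
For general $s$, the map $\kappa\colon\cM_s\to\Omega_s$ is surjective.
\end{prop}

\begin{proof}
Embed $S$ in $P\times\bP^l$ and let $S_\infty$ be its intersection with a general hyperplane of $\bP^l$. Then $S_\infty$ is smooth and $S^\circ=S\setminus S_\infty$ is affine. Let $\mathrm{res}\colon K\to K^\circ$ be the restriction to the analogous complex for $S^\circ$. There is a distinguished triangle
\[
K_\infty\longrightarrow K\longrightarrow K^\circ\longrightarrow,
\qquad K_\infty=(g|_{S_\infty})_+\omega_{S_\infty}[-1].
\]
For $j>0$ we have $H^j(K^\circ)=0$, so $H^j(K_\infty)\to H^j(K)$ is surjective. By the decomposition theorem for $K_\infty$, there is a morphism $H^j(K)[-j]\to K$ that factors through $K_\infty$ and induces the identity on $H^j$. Its composite with $\mathrm{res}$ is zero.

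The ring $\cD$ is noetherian of finite global dimension. We thus obtain bounded complexes $Q^-$ and $Q^+$ of finitely generated projective $\cD$-modules, and a quasi-isomorphism
\[
Q^-\oplus Q^+\longrightarrow K .
\]
Here $Q^-$ resolves $\tau_{\leq0}K$ and lies in degrees $\leq0$, and the map $Q^+\to K^\circ$ is null-homotopic. These data, including the homotopy, are defined over $A$ after enlarging it. By Lemma \ref{spreading}, for general $s$,
\[
H^n_{\dR}(S_s)=H^0(Q^-_A\otimes_{\cD_A}\cO_s)\oplus H^0(Q^+_A\otimes_{\cD_A}\cO_s).
\]
The second summand restricts to zero on the dense open subset $S^\circ_s$, so $\kappa$ kills it. The first is a quotient of $H^0(Q^-_A)$ by right exactness, so it lies in the image of $\cM_s$. Finally, $S_s$ lifts to $W_2(k)$ because $A$ is smooth over $\bZ$, and we may assume $n<p$. The assertion follows from Theorem \ref{DI}.
\end{proof}

By the decomposition theorem, we can write
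\begin{equation}\label{isotypic}
\cM=\cT\oplus\bigoplus_i\cV_i\otimes_{\bC}M_i .
\end{equation}
Here $\cT|_U=0$, the $\cV_i$ are pairwise non-isomorphic simple modules with support $P$, and the $M_i$ are nonzero finite-dimensional vector spaces. Write $\cV_i|_U=\omega_U\otimes L_i$. The module $\cV_i$ is the unique simple submodule of its localization to $U$. So the connections $L_i$ are simple and pairwise non-isomorphic, and
\[
H=\bigoplus_iL_i\otimes M_i,\qquad \End_\nabla(H)=\prod_i\End(M_i).
\]
The $\cD$-submodule of $\cM/\cT$ generated by $\Omega$ has the form
\begin{equation}\label{generated}
\bigoplus_i\cV_i\otimes N_i
\end{equation}
for subspaces $N_i\subset M_i$. The module $\cM_A$ is finitely generated by Lemma \ref{finiteness}. So we may assume that \eqref{isotypic} and \eqref{generated} hold over $A$, with $M_{i,A}$ free and $N_{i,A}$ a direct summand.

\subsection{Frobenius on the isotypic components}

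\begin{prop}\label{tensor}
For general $s$, there are subspaces $Z_i\subset M_{i,s}$ with the following properties at the generic point of $U_s$.
\begin{enumerate}
\item The map $c\colon H_s\to F^*\lambda_s$ kills $\bigoplus_iL_{i,s}\otimes Z_i$.
\item For any decompositions $M_{i,s}=Z_i\oplus M_i'\oplus M_i''$, we have
\[
c\Bigl(\bigoplus_iL_{i,s}\otimes M_i'\Bigr)\cap c\Bigl(\bigoplus_iL_{i,s}\otimes M_i''\Bigr)=0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\overline{Y}$ be a smooth projective compactification of $S_U\times_US_U$. Restriction, the K\"unneth projection and Poincar\'e duality give a map
\begin{equation}\label{fixed part}
H^{2m}_{\dR}(\overline{Y})\longrightarrow H\otimes H\cong\End(H).
\end{equation}
By the theorem of the fixed part \cite[Th\'eor\`eme 4.1.1]{del71}, its image is the space of horizontal sections, which is $\prod_i\End(M_i)$. Enlarge $A$ so that $\overline{Y}_A$ is smooth and projective and this description of the image holds over $A$. We may also assume that all Hodge and de Rham cohomology modules involved are projective, that the Hodge spectral sequences degenerate, and that the Poincar\'e pairing is perfect.

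Lift $A\to k$ to $A\to W(k)$. Let $\sigma$ be the Frobenius of $W(k)$, and let $\widehat{U}$ be the $p$-adic completion of $U_{W(k)}$. We denote by $F$ the $\sigma$-linear Frobenius lift $t_j\mapsto t_j^p$ on $\widehat U$. A hat denotes base change to $\widehat U$, or to $W(k)$ in the case of $M_i$. The comparison with crystalline cohomology \cite{bo78} gives the Frobenius
\[
\Phi\colon F^*\widehat H\longrightarrow\widehat H,\qquad \langle\Phi x,\Phi y\rangle=p^m\langle x,y\rangle .
\]
The transpose of $\Phi$ is $\Psi=p^m\Phi^{-1}\colon\widehat H\to F^*\widehat H$, which is therefore integral.

For $a\in\End(\widehat H)[1/p]$, put $\vartheta(a)=\Phi\circ F^*a\circ\Phi^{-1}$. The Frobenius of $\widehat H\otimes\widehat H$ corresponds to $p^m\vartheta$. After base change to $W(k)$, the source of \eqref{fixed part} is $H^{2m}_{\mathrm{crys}}(\overline Y_s/W(k))$, and the map commutes with Frobenius by functoriality. Hence $\vartheta$ preserves the algebra
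\[
\prod_i\End(\widehat M_i[1/p]).
\]
It acts there as an injective $\sigma$-linear ring homomorphism, hence as an automorphism.

This automorphism permutes the factors. By the Skolem--Noether theorem, it is induced on each factor by a $\sigma$-linear bijection of the underlying vector spaces. Since $\Psi\circ\vartheta(a)=F^*a\circ\Psi$, there is a permutation $i\mapsto i'$ such that
\[
\Psi=\bigoplus_i\Psi_i\otimes\psi_i,\qquad
\Psi_i\colon\widehat L_i[1/p]\to F^*\widehat L_{i'}[1/p],\qquad
\psi_i\colon\widehat M_i[1/p]\to\sigma^*\widehat M_{i'}[1/p].
\]
Rescale the two factors by opposite powers of $p$ so that the matrix of $\psi_i$ is integral and has a unit entry. Then $\Psi_i$ is integral, because $\Psi$ is.

Let bars denote reduction modulo $p$, and put $Z_i=\Ker\overline\psi_i$. Then $\overline\Psi$ kills $\bigoplus_iL_{i,s}\otimes Z_i$. It maps the two submodules in (2) into
\[
\bigoplus_iF^*L_{i',s}\otimes\overline\psi_i(M_i')
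\quad\text{and}\quad
\bigoplus_iF^*L_{i',s}\otimes\overline\psi_i(M_i''),
\]
whose intersection is zero. So (1) and (2) hold with $\overline\Psi$ in place of $c$. Both properties depend only on the kernel of the map. The kernel of $\overline\Psi$ is the orthogonal complement of the image of $\overline\Phi$, which is $\Ker c$ by Lemma \ref{relative cartier} (3).
\end{proof}

\subsection{Proof of torsion-freeness}

\begin{proof}[Proof of Theorem \ref{torsion free}]
Let $s$ be general, and take $Z_i$ as in Proposition \ref{tensor}. Choose a complement $M_i'$ of $N_{i,s}\cap Z_i$ in $N_{i,s}$, and a complement $M_i''$ of $Z_i\oplus M_i'$ in $M_{i,s}$. Define submodules of $\cM_s$ by
\[
\cM^0=\bigoplus_i\cV_{i,s}\otimes Z_i,\qquad
\cM'=\bigoplus_i\cV_{i,s}\otimes M_i',\qquad
\cM''=\bigoplus_i\cV_{i,s}\otimes M_i''.
\]
By \eqref{kappa rules}, their images under $\kappa$ are $\cO_s$-submodules of $\Omega_s$. Since $\Omega_s$ is torsion-free, we may compute $\kappa$ at the generic point of $U_s$, where Lemma \ref{relative cartier} (2) applies. This gives $\kappa(\cT_s)=0$ and $\kappa(\cM^0)=0$.

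The two subspaces in Proposition \ref{tensor} (2) are horizontal by Lemma \ref{relative cartier} (1). By Cartier descent \cite[Theorem 5.1]{kat70}, they are $F^*\lambda'$ and $F^*\lambda''$ for subspaces $\lambda'$ and $\lambda''$ of the generic fiber of $\lambda_s$. We have $\lambda'\cap\lambda''=0$. Lemma \ref{relative cartier} (2) shows that
\[
\kappa(\cM')\subset\omega_{U_s}\otimes\lambda',\qquad
\kappa(\cM'')\subset\omega_{U_s}\otimes\lambda''.
\]
Together with Proposition \ref{surjective}, this yields
\[
\Omega_s=\kappa(\cM')\oplus\kappa(\cM'').
\]

The $\cD_s$-submodule of $\cM_s$ generated by $\Omega_s$ is $\sum_I\Omega_s\partial^I$. By \eqref{kappa rules}, its image under $\kappa$ is $C(\Omega_s)$. By \eqref{generated}, this submodule lies between $\cM'$ and $\cM'\oplus\cM^0$ modulo $\cT_s$. Therefore $C(\Omega_s)=\kappa(\cM')$. The cokernel of $C$ is thus isomorphic to $\kappa(\cM'')$, which is torsion-free.
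\end{proof}

\section{$F$-purity along log canonical centers}

\subsection{Minimal strata}

Let $(X,\Delta)$ be a complex log canonical pair with $r(K_X+\Delta)$ Cartier. We recall two results.

\begin{thm}[{\cite[Theorem 9.1]{fuj11}}]\label{centers}
There are finitely many lc centers. An intersection of lc centers is a union of lc centers. A minimal lc center is normal.
\end{thm}

\begin{thm}[{\cite[Theorems 1.34, 4.16 and 4.19]{kol13}}]\label{dlt}
There is a projective, birational and crepant morphism $(Y,\Delta_Y)\to(X,\Delta)$ from a dlt pair. For any such morphism, call the lc centers of $(Y,\Delta_Y)$ \emph{strata}. Then the following statements hold.
\begin{enumerate}
\item The images of the strata are the lc centers of $(X,\Delta)$.
\item Each stratum $S$ is normal, and $(Y,\Delta_Y)$ has simple normal crossings at the generic point of $S$.
\item The residue map identifies $r(K_Y+\Delta_Y)|_S$ with $r(K_S+\Delta_S)$ for an effective $\bQ$-divisor $\Delta_S$. If $S$ is a minimal stratum, then $(S,\Delta_S)$ is klt.
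\end{enumerate}
\end{thm}

\begin{setting}\label{local setting}
Suppose that $X$ is affine, that $r(K_X+\Delta)$ has a generator $\eta$, and that an lc center $W$ is contained in all lc centers. Choose a minimal stratum $S$ that maps onto $W$. Put $B=H^0(S,\cO_S)$, a domain that is finite over $\cO(W)$. Let $\eta_S$ be an $r$-th root of $\Res_S\eta$, as in Lemma \ref{adjunction}. It is defined over a cyclic extension of $\bC(S)$, whose Galois group acts on $\eta_S$ by a character $\chi$. Let $S'$ be an equivariant projective resolution of the normalization of $S$ in this extension.
\end{setting}

\begin{lem}\label{eigenspace}
The $\chi$-eigenspace of $H^0(S',\omega_{S'})$ is $B\eta_S$.
\end{lem}

\begin{proof}
The crepant pullback of $\Delta_S$ to $S'$ is $-\mathrm{div}(\eta_S)$. Its coefficients are integers. They are less than $1$ because $(S,\Delta_S)$ is klt \cite[Corollary 2.43]{kol13}. So $\eta_S$ is regular.

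Conversely, an element of the eigenspace is $f\eta_S$ with $f\in\bC(S)$. Let $\Gamma\subset S$ be a prime divisor with coefficient $\delta\geq0$ in $\Delta_S$. Let $\Gamma'\subset S'$ be a prime divisor above it, with ramification index $e$. Then
\[
0<\ord_{\Gamma'}(f\eta_S)+1=e\,(\ord_\Gamma f+1-\delta).
\]
Thus $\ord_\Gamma f\geq0$, and $f\in B$ by normality.
\end{proof}

\begin{prop}\label{dichotomy}
In Setting \ref{local setting}, let $s$ be general with $p\equiv1\pmod r$. If $C(B_s\eta_S)=0$, then $(X_s,\Delta_s)$ is $F$-pure at no point of $W_s$. Otherwise it is $F$-pure at every point of $W_s$.
\end{prop}

\begin{proof}
The characters of the Galois group take values in $\bF_p^\times$, so $C$ preserves each eigenspace. By Lemma \ref{eigenspace}, there is a map $\varphi_B\colon B_s\to B_s$ with $C(f\eta_S)=\varphi_B(f)\eta_S$. By Lemma \ref{adjunction}, it extends $\varphi_W$. If $\varphi_B=0$, then $\varphi_W=0$, which proves the first assertion.

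Suppose that $\varphi_B\neq0$. Then $\varphi_B(B_s)$ is a nonzero ideal of the domain $B_s$. The quotient $B_s/\varphi_B(B_s)$ is a direct summand of the cokernel of $C$ on $H^0(S'_s,\omega_{S'_s})$. It is torsion-free by Theorem \ref{torsion free}, applied to $S'\to\Spec B$. Hence it is zero, and $\varphi_B(b)=1$ for some $b\in B_s$.

We may assume that $W_s$ is normal and that $p$ does not divide the degree $d$ of $B_s$ over $\cO(W_s)$. Then $\Tr(b)\in\cO(W_s)$, and Lemma \ref{trace} gives $\varphi_W(\Tr b)=d$. This is a unit, so Lemma \ref{adjunction} concludes the proof.
\end{proof}

\subsection{The non-$F$-pure locus}

\begin{thm}\label{lc thm}
Let $(X,\Delta)$ be a complex log canonical pair with $r(K_X+\Delta)$ Cartier. For general $s$ with $p\equiv1\pmod r$, the non-$F$-pure locus of $(X_s,\Delta_s)$ is a union of subvarieties $W_s$, where $W$ is an lc center. In particular, $(X_s,\Delta_s)$ is $F$-pure if it is so at the generic point of $W_s$ for every minimal lc center $W$. If $\Delta=0$, both assertions hold for all general $s$.
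\end{thm}

\begin{proof}
For an lc center $W$, let $X_W$ be the complement of the lc centers that do not contain $W$. Put $W^\circ=W\cap X_W$. By Theorem \ref{centers}, the finitely many sets $W^\circ$ cover $X$. Cover $W^\circ$ by finitely many affine open subsets of $X_W$ that meet $W$ and on which $r(K_X+\Delta)$ is trivial. Each of them satisfies the hypotheses of Setting \ref{local setting}.

By Proposition \ref{dichotomy}, the pair is $F$-pure at a point of $W^\circ_s$ if and only if it is so at the generic point of $W_s$. Thus the non-$F$-pure locus is a union of sets $W^\circ_s$. It is closed, so it is a union of sets $W_s$. The second assertion follows because every lc center contains a minimal one.

Now let $\Delta=0$. Working on a finite open cover, we may assume that $X$ has an index one cover $X'\to X$. The variety $X'$ is log canonical with $K_{X'}$ Cartier, and its lc centers map onto lc centers of $X$ \cite[Corollary 2.43]{kol13}. A local Frobenius splitting of $X_s$ extends over the \'etale locus of $X'_s\to X_s$, and then over $X'_s$ by normality. Conversely, $\cO_{X_s}$ is a direct summand of $\cO_{X'_s}$. So the non-$F$-pure locus of $X_s$ is the image of that of $X'_s$, and the case $r=1$ applies.
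\end{proof}

\begin{cor}\label{codim three}
Let $X$ be a normal $\bQ$-Gorenstein log canonical complex variety whose lc centers have codimension at most three. Then $X$ is of dense $F$-pure type.
\end{cor}

\begin{proof}
As in the preceding proof, it suffices to treat finitely many instances of Setting \ref{local setting} simultaneously, all with $r=1$. Then $\Delta_S=0$, and $S$ has canonical singularities and trivial canonical sheaf. The general fibers of $S'\to\Spec B$ have dimension at most two. Fix one in each instance. It is a point, an elliptic curve, or a surface birational to a K3 surface or an abelian surface. By \eqref{hasse formula} and Proposition \ref{dichotomy}, it suffices to find a dense set of $s$ at which all these fibers have nonzero Hasse invariant.

This condition is birationally invariant. For odd $p$, it is unchanged if an elliptic curve is replaced by its square, or an abelian surface by its Kummer surface. So we may assume that we have finitely many K3 surfaces over $A$. Every dense open subset of $\Spec A$ has a point over a number field. After a finite extension of that field, each specialized K3 surface has ordinary reduction at a set of places of density one \cite{bz09}. These finitely many sets have infinite intersection, which proves the claim.
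\end{proof}

\section{Application to Shimura varieties}

\subsection{Arbitrary Shimura data}

In this subsection $(G,X)$ is a Shimura datum with reflex field $E$. Let $K$ be neat. Let
\[
\pi\colon\Sh^\Sigma_K(G,X)_{\bC}\longrightarrow\Sh_K^{\min}(G,X)_{\bC}
\]
be the morphism from a smooth projective toroidal compactification whose boundary $D$ has simple normal crossings. Put $\Delta=\pi_*D$. This divisor is zero unless $G^{\mathrm{ad}}$ has a factor $\mathrm{PGL}_{2,\bQ}$.

\begin{thm}[Mumford, Pink]\label{boundary}
The following statements hold.
\begin{enumerate}
\item The line bundle $\omega(D)$ is the pullback of a line bundle under $\pi$.
\item Each stratum of $D$ maps onto the closure of a boundary stratum $Z$ of the minimal compactification, and every $Z$ occurs.
\item To $Z$ are attached a pure Shimura datum $(G_Z,X_Z)$ with reflex field contained in $E$, and a representation $G_Z\to\mathrm{GSp}(V_Z)$ of Hodge type $\{(-1,0),(0,-1)\}$, possibly zero. Let $S$ be minimal among the strata of $D$ that map onto $\overline Z$. Then $S\cap\pi^{-1}(Z)$ has a finite \'etale cover by an abelian scheme $\cB_Z\to Z'$. Here $Z'$ is finite over $Z$ and is a component of a Shimura variety for $(G_Z,X_Z)$, and the rational homology of $\cB_Z$ is given by $V_Z$.
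\end{enumerate}
\end{thm}

\begin{proof}
For (1), see \cite[Proposition 3.4]{mum77}. For (2) and (3), see \cite[Chapters 3, 6 and 7]{pin90}, and \cite[12.1]{pin90} for the reflex field. The space $V_Z$ is the weight $-1$ part of the unipotent radical of the boundary component.
\end{proof}

By (1), the pair $(\Sh_K^{\min},\Delta)$ is log canonical with $r=1$, and $\pi$ is a morphism as in Theorem \ref{dlt}. By (2), its proper lc centers are the closures of the boundary strata.

\begin{thm}\label{shimura}
Fix a model of $\Sh_K^{\min}(G,X)$ over $\cO_E[1/N]$.
\begin{enumerate}
\item Suppose that $K$ is neat. For all but finitely many places $v$, the non-$F$-pure locus of the geometric fiber of $(\Sh_K^{\min},\Delta)$ at $v$ is a union of boundary strata. A stratum $Z$ occurs if and only if the reduction of $\cB_Z$ is not generically ordinary.
\item Let $K$ be arbitrary. The fiber of $\Sh_K^{\min}(G,X)$ at $v$ is $F$-pure for all but finitely many of the places $v$ with $E_v=\bQ_p$.
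\end{enumerate}
\end{thm}

\begin{proof}
Take $A\supset\cO_E[1/N]$. After any enlargement of $A$, all but finitely many places of $E$ lie below a closed point of $\Spec A$. So it suffices to argue for general $s$.

(1) By Theorem \ref{lc thm}, we only have to decide $F$-purity at the generic point of $W_s$ for $W=\overline Z$. Over a dense open subset of $Z'$, the pullback of $\eta_S$ to $\cB_Z$ is $\alpha\wedge\theta$. Here $\alpha$ generates $\omega_{Z'}$, and $\theta$ generates the invariant relative top forms. Let $h$ be the Hasse invariant of $\cB_{Z,s}$. By \eqref{hasse formula} and Lemma \ref{adjunction}, the map
\[
f\longmapsto C(hf\alpha)/\alpha
\]
on $k(Z'_s)$ extends $\varphi_W$. By Lemma \ref{trace}, $\varphi_W$ is nonzero if and only if $h$ is nonzero.

(2) Suppose first that $K$ is neat. By (1), we must show that each $\cB_{Z,s}$ is generically ordinary when $s$ lies over a place with $E_v=\bQ_p$. We may assume that $V_Z\neq0$. The image of $(G_Z,X_Z)$ in $\mathrm{GSp}(V_Z)$ is a Shimura datum $(G',X')$ of Hodge type, with reflex field $E'\subset E$. After passing to a finite cover, $Z'$ maps onto a component of a Shimura variety for $(G',X')$, and $\cB_Z$ is isogenous to the pullback of the universal abelian scheme.

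For almost all $p$, the level of this Shimura variety is hyperspecial. The $\mu$-ordinary locus is then dense in the special fiber of its integral canonical model \cite{wor13}. Since the completion of $E'$ at $v$ is $\bQ_p$, the conjugacy class of $\mu$ equals its Galois average. So $\mu$-ordinary points are ordinary. For general $s$, the variety $Z'_s$ dominates a geometric component of this special fiber. Hence $\cB_{Z,s}$ is generically ordinary.

For arbitrary $K$, choose a neat open normal subgroup $K'\subset K$. Then $\Sh_K^{\min}$ is the quotient of $\Sh_{K'}^{\min}$ by $K/K'$. Modulo almost all places, its structure sheaf is a direct summand of that of $\Sh_{K'}^{\min}$. A direct summand of an $F$-pure ring is $F$-pure.
\end{proof}

\begin{rem}\label{picard}
For a Picard modular surface attached to an imaginary quadratic field $E$, each $\cB_Z$ is an elliptic curve with complex multiplication by $E$. By Theorem \ref{shimura} (1), at neat level the cusps are not $F$-pure at almost all inert primes. By contrast, if $E=\bQ$, as for the groups of type $E_7$ over $\bQ$, then $F$-purity holds at almost all primes.
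\end{rem}

\subsection{Siegel modular varieties}

Let $k=\overline{\bF}_p$, $g\geq2$, $N\geq3$ and $p\nmid N$. We write $\cA_{g}$ for the moduli space over $k$ of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. Let $\cA_g^\Sigma$ be a smooth toroidal compactification whose boundary $D$ has simple normal crossings. Let $\omega$ be the Hodge line bundle, and put
\[
\cA_g^{\min}=\mathrm{Proj}\bigoplus_{j\geq0}H^0(\cA_g^\Sigma,\omega^j).
\]
We use the following facts from \cite[IV.5.7, IV.6.7 and V.2.5]{fc90}.
\begin{itemize}
\item The variety $\cA_g^{\min}$ is normal, $\omega$ descends to it, and its boundary has codimension $g$.
\item The log canonical bundle of $(\cA_g^\Sigma,D)$ is $\omega^{g+1}$.
\item The boundary of $\cA_g^{\min}$ is a union of locally closed strata $Z\cong\cA_{g-\rho}$, with $1\leq\rho\leq g$. Above each $Z$ there is a stratum $S$ of $D$, closed in the preimage of $Z$, that is isomorphic over $Z$ to the $\rho$-th power of the universal abelian scheme.
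\end{itemize}
In \emph{loc.\ cit.} these facts are stated over $\bZ[\zeta_N,1/N]$. Our $\cA_g^{\min}$ is the normalization of the special fiber. The normalization map is bijective, since the fibers of $\cA_g^\Sigma$ over the special fiber are connected. Each $Z$ lifts to it, since $S\to\cA_g^{\min}$ contracts the fibers of $S\to Z$.

Let $\Ha$ denote the Hasse invariant of the universal abelian scheme.

\begin{lem}\label{hasse split}
At every closed point $z$ of $\cA_{g'}$, where $g'\geq1$, we have $\Ha^{p-1}\notin\fm_z^{[p]}$.
\end{lem}

\begin{proof}
Let $\mathcal E$ and $\mathcal W$ be the Hodge and conjugate subbundles of $H^1_{\dR}$. Both are Lagrangian. The bundle $\mathcal W\cong F^*(H^1_{\dR}/\mathcal E)$ has local bases of horizontal sections. Up to a unit, $\Ha$ is the determinant of the pairing between $\mathcal E$ and $\mathcal W$.

Let $a=\dim(\mathcal E_z\cap\mathcal W_z)$. Choose a local basis $(e_i)$ of $\mathcal E$ and a horizontal local basis $(w_j)$ of $\mathcal W$, with $e_i(z)=w_i(z)$ for $i\leq a$. At $z$, the first $a$ rows and columns of the matrix $\langle e_i,w_j\rangle$ vanish, and the remaining block is invertible. For $i,j\leq a$, we have at $z$
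\[
d\langle e_i,w_j\rangle=\langle\nabla e_i,w_j\rangle=\langle\nabla e_i,e_j\rangle .
\]
The Kodaira--Spencer map $\mathrm{Sym}^2\mathcal E\to\Omega^1$ is an isomorphism. So there are local coordinates $t_{ij}=t_{ji}$ at $z$ with $dt_{ij}=\langle\nabla e_i,e_j\rangle$ at $z$. Taking the Schur complement of the invertible block, we get
\[
\Ha\equiv\gamma\det(t_{ij})_{i,j\leq a}\pmod{\fm_z^{a+1}}
\]
for some $\gamma\in k^\times$. Thus the monomial $(t_{11}\cdots t_{aa})^{p-1}$ has nonzero coefficient in the power series $\Ha^{p-1}$. It does not belong to the monomial ideal $\fm_z^{[p]}$.
\end{proof}

\begin{thm}\label{siegel}
Let $z$ be a closed point of a boundary stratum $Z\cong\cA_{g-\rho}$. Then $\cA_g^{\min}$ is $F$-pure at $z$ if and only if $z$ is ordinary or $\rho\leq p-1$. In particular, $\cA_g^{\min}$ is $F$-pure if and only if $p\geq g$.
\end{thm}

\begin{proof}
Choose an affine neighborhood of $z$ in which $Z$ is closed and $\omega^{g+1}$ has a generator $\eta$. The boundary has codimension at least two, so $\eta$ generates the canonical sheaf. Construction \ref{phi} applies with $\Delta=0$ and $r=1$.

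The residue of $\eta$ along $S$ vanishes nowhere. After shrinking, it equals $\alpha\wedge\theta$, where $\alpha$ generates $\omega_Z$ and $\theta$ generates the invariant relative top forms. The Hasse invariant $h$ of $S\to Z$ is a unit multiple of $\Ha^\rho$. By Lemma \ref{adjunction} and \eqref{hasse formula},
\[
\varphi_Z(f)=C(hf\alpha)/\alpha .
\]
The coordinate formula for $C$ shows that this is a unit at $z$ for some $f$ if and only if $h\notin\fm_z^{[p]}$ (cf.\ \cite{fed83}). So $F$-purity at $z$ is equivalent to $\Ha^\rho\notin\fm_z^{[p]}$.

This holds if $z$ is ordinary, which includes the case $\rho=g$. It holds if $\rho\leq p-1$ by Lemma \ref{hasse split}. It fails if $z$ is not ordinary and $\rho\geq p$, since then $\Ha\in\fm_z$.

Finally, the interior is smooth, and $\cA_{g-\rho}$ has non-ordinary points exactly when $\rho\leq g-1$. So a non-$F$-pure point exists if and only if $p\leq g-1$.
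\end{proof}

\appendix

\section{Two lemmas on Weyl algebras}

We use the notation of Section 3.

\begin{lem}\label{finiteness}
The ring $\cD_A$ is noetherian, and the $\cD_A$-modules $H^j(K_A)$ are finitely generated.
\end{lem}

\begin{proof}
The graded ring of $\cD_A$ for the order filtration is the polynomial ring $A[t,\xi]$, which gives the first assertion. Filter $K_A$ by placing $\Omega^{n+i}\otimes\partial^I$ in filtration degree $|I|-i$. The graded complex is the \v{C}ech complex of the Koszul complex of $\sum_j\xi_j\,dt_j$. The latter is a bounded complex of coherent sheaves on $S_A\times\bA^w$, which is projective over $\Spec A[t,\xi]$. Its hypercohomology is therefore finitely generated. The filtration is exhaustive and bounded below, and $\mathrm{gr}\,H^j(K_A)$ is a subquotient of $H^j(\mathrm{gr}\,K_A)$. This proves the second assertion.
\end{proof}

\begin{lem}\label{spreading}
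Let $Q_A$ be a bounded complex of finitely generated projective $\cD_A$-modules. Let $Q_A\to K_A$ be a map that becomes a quasi-isomorphism over $\bC$. For general $s$, it induces isomorphisms
\[
H^j(Q_A\otimes_{\cD_A}\cO_s)\cong H^{n+j}_{\dR}(S_s).
\]
\end{lem}

\begin{proof}
The cohomology of the cone is $A$-torsion, and it is finitely generated over $\cD_A$ by Lemma \ref{finiteness}. So it vanishes after inverting one element of $A$. The terms of $K_A$ have the form $M\otimes_{\cO_A}\cD_A$. Such modules are acyclic for $-\otimes_{\cD_A}\cO_A$, because $\cD_A$ is flat over $\cO_A$. Hence
\[
Q_A\otimes_{\cD_A}\cO_A\longrightarrow K_A\otimes_{\cD_A}\cO_A
\]
is a quasi-isomorphism of bounded complexes of flat $A$-modules. It remains one after tensoring with $k$. The target then becomes the shifted \v{C}ech--de Rham complex of $S_s$.
\end{proof}

\end{document}
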